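\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Herm}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Isothermic tori with one family of spherical curvature lines\\ and their Bonnet pairs}
\author{Claude}
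\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bobenko, Hoffmann, and Sageman-Furnas classified isothermic tori with one generic family of planar curvature lines. They left open whether such a torus can close after a single period of its reparametrization function.

We classify all smooth isothermic tori with one family of spherical curvature lines, with no genericity assumption. Apart from tori of revolution, they are governed by the Lam\'e equation, and we list the spectral data that occur. Every datum in the list is realized, in every rectangular conformal class, by real analytic tori that close after a single period.

We determine exactly which data lead to compact Bonnet pairs: all those of the generic planar case, and a countable family of new ones. None of these Bonnet surfaces is embedded. More generally, two embedded closed surfaces of any genus never form a Bonnet pair.
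\end{abstract}

\tableofcontents

\section{Introduction}

A surface is isothermic if it has conformal curvature line coordinates. Isothermic tori with a family of planar or spherical curvature lines have more than once settled a global question. Wente's constant mean curvature tori~\cite{Wente86} are of this kind~\cite{Abresch,Walter}. So are the tori from which Bobenko, Hoffmann, and Sageman-Furnas~\cite{Bonnet} built the first compact \emph{Bonnet pairs}: two immersions of a closed oriented surface that have the same metric and mean curvature, and do not differ by a rigid motion.

The planar case goes back to Darboux~\cite{Darboux}, and its global theory is the subject of~\cite{BHS}. There, a cylinder with one generic family of closed planar curvature lines is described by a rhombic lattice with $\tau=\frac12+i\lambda$, $0<\lambda<\lambda_0\approx0.3547$, and by a free reparametrization function $w(v)$. A torus closes after one period of $w$ or after several~\cite[Theorems 5 and 7]{BHS}. Existence in the first case was left open.

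Isothermic surfaces belong to M\"obius geometry, where the natural hypothesis is that the curvature lines are spherical. Bernstein~\cite{Bernstein} found tori with two such families. Cho, Pember, and Szewieczek~\cite{CPS} showed that a Lie applicable surface with exactly one such family is swept out by a constrained elastic curve, and they raised the closing problem for tori. Hoffmann and Szewieczek~\cite{HS} developed the discrete theory, in which nets and tori arise by folding a holomorphic map. The holomorphic maps that we meet below are also the Gauss maps of minimal surfaces of Enneper type~\cite{Wente92}. Their period problems were studied in~\cite{FHM} for rectangular lattices and in~\cite{Toro} for rhombic ones.

In Section~\ref{sec:local} we derive immersion formulas from the Lam\'e equation $y''=(2\wp+E)y$. The unfolding used there is a smooth version of the one in~\cite{HS}, and the link between constrained elastica and the Lam\'e equation appears in~\cite{Heller}.

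Section~\ref{sec:global} contains the classification. Theorem~\ref{thm:tori} states that these formulas give every smooth isothermic torus with one family of spherical curvature lines, other than the tori of revolution. Umbilics are allowed, and the spheres are not assumed to vary smoothly or generically. The possible pairs $(\tau,E)$ are listed in Lemma~\ref{lem:closed}. The planar tori account for one pair for each $\lambda\le\lambda_0$. In addition, \emph{every} rectangular or rhombic lattice, and their trigonometric limit, carries infinitely many pairs whose tori have no planar M\"obius image.

Theorem~\ref{thm:existence} shows that every pair in the list is realized by real analytic tori that close after exactly one period, of any prescribed length. This answers the question of~\cite{BHS} for all $\tau$. The proof treats the closing condition as a problem of control theory. Theorem~\ref{thm:embeddedtori} discusses which of the tori are embedded.

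In Section~\ref{sec:bonnet} we turn to Bonnet pairs. Theorem~\ref{thm:bonnet} says exactly which pairs $(\tau,E)$ produce compact ones. All $\lambda<\lambda_0$ do, and so does a countable dense set of $\lambda>\lambda_0$, for which the curvature lines are not planar. Each of them does so in every rectangular conformal class.

The examples of~\cite{Bonnet} are immersed, and one may hope for embedded ones in the larger class. Section~\ref{sec:embedded} rules this out in any genus. Theorem~\ref{thm:noembedded} shows that the two members of a compact Bonnet pair are never both embedded, and that neither is embedded if they are regularly homotopic. The first statement is an application of the positive mass theorem with corners~\cite{Witten,ShiTam,Miao}. Spinorial rigidity results like the second are known for mean convex boundaries~\cite{HMZ,Montiel}; our argument needs no sign condition.

We leave three points open. We do not determine which rhombic conformal classes occur, nor which pairs $(\tau,E)$ with rhombic $\tau$ have embedded tori. Nor do we exclude that an embedded surface has an immersed Bonnet mate in another regular homotopy class.

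\section{Preliminaries}

\subsection{Isothermic surfaces in the light cone}

We regard $S^3$ as the projectivized forward light cone $\mathcal L$ of $\R^{4,1}$. Spheres and planes are the sets $s^\perp$ with $s$ a unit spacelike vector. Bivectors act by $(x\wedge y)z=\ip{x,z}y-\ip{y,z}x$.

Fix a unit timelike vector $p$ and a unit vector $o\perp p$, and put $\R^3=\{o,p\}^\perp$. A conformal immersion $f(u,v)$ into $\R^3$ with metric $e^{2h}(du^2+dv^2)$ has the lift
\begin{equation}\label{eq:lift}
\psi=e^{-h}\Big(f+\tfrac{1-|f|^2}{2}\,o+\tfrac{1+|f|^2}{2}\,p\Big),\qquad \ip{d\psi,d\psi}=du^2+dv^2 .
\end{equation}
The coordinates follow the curvature lines exactly when
\begin{equation}\label{eq:moutard}
\psi_{uv}=\mu\psi
\end{equation}
for a function $\mu$. We then call $\psi$ isothermic. An \emph{isothermic torus} is a smooth isothermic $\psi:\R^2\to\mathcal L$ that is invariant under a lattice. It is \emph{embedded} if it induces an embedding of the quotient by the lattice of all its periods.

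\begin{lemma}\label{lem:revolution}
An isothermic torus with $\mu\equiv0$ is M\"obius equivalent to a torus of revolution.
\end{lemma}
\begin{proof}
We have $\psi=A(u)+B(v)$, and the spans $S_1,S_2$ of the vectors $A'$ and $B'$ are orthogonal. So one of them, say $S_1$, has dimension at most two. A line, an indefinite plane, or a degenerate plane contains no bounded unit speed curve defined on $\R$. Hence $S_1$ is a spacelike plane. The components of $\psi$ in $S_1$ and $S_1^\perp$ depend only on $u$ and only on $v$, respectively. Their squared lengths add up to zero, so both are constant. Thus the $u$-curves are orbits of the rotations of $S_1$.
\end{proof}

\subsection{Curves in a sphere}

Write $\R^{4,1}=\Herm\oplus\R\e$, where $\e$ is a unit vector and $\Herm$ is the space of Hermitian $2\times2$ matrices with $\ip{X,X}=-\det X$. The group $\mathrm{SL}_2(\C)$ acts by $X\mapsto SXS^*$. A unit speed curve in $\mathcal L\cap\Herm$ has the form
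\[
\Psi=yy^*,\qquad \det(y,y_u)=1,\qquad y_{uu}=qy,
\]
where $y(u)\in\C^2$ is unique up to sign. We call $q$ its \emph{potential}. The corresponding curve in the Riemann sphere is $\gamma=y_1/y_2$. Its Schwarzian derivative is $-2q$, so its vertices are the zeros of $\Im q$.

The unit vector $\Xi=i(y_uy^*-yy_u^*)$ is orthogonal to $\Psi,\Psi_u,\Psi_{uu}$, and direct computation gives
\begin{equation}\label{eq:frame}
\begin{gathered}
\ip{\Psi,\Psi_{uu}}=-1,\qquad \ip{\Psi_{uu},\Psi_{uu}}=-4\Re q,\qquad \Xi_u=-2\Im q\,\Psi,\\
\Psi_{uuu}=2\Re q_u\,\Psi+4\Re q\,\Psi_u-2\Im q\,\Xi .
\end{gathered}
\end{equation}
In particular, the curve is a circle if $\Im q\equiv0$ and spans $\Herm$ otherwise. If $y$ is holomorphic in $z=u+iw$, then also
\begin{equation}\label{eq:holframe}
\Psi_w=\Xi,\qquad \Psi_{ww}=\Psi_{uu}-4\Re q\,\Psi .
\end{equation}

\subsection{The Lam\'e equation}

Let $\wp,\zeta$ be the Weierstrass functions of $\Lambda=2\pi(\Z+\tau\Z)$, where $\tau=i\lambda$ (\emph{rectangular}) or $\tau=\frac12+i\lambda$ (\emph{rhombic}) with $\lambda>0$. We include the \emph{trigonometric} limit $\lambda=\infty$, in which $\Lambda=2\pi\Z$, $\wp(z)=\frac14\sin^{-2}\frac z2-\frac1{12}$, and $\vartheta_1$ is replaced by the sine. Put
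\[
I=(0,2\pi\lambda),\qquad \Delta(E)=4E^3-g_2E-g_3,\qquad e_1=\wp(\pi),\qquad L(\alpha)=\frac{\vartheta_1'(\alpha/2\,|\,\tau)}{\vartheta_1(\alpha/2\,|\,\tau)} .
\]
Let $E_*\in\R$ be the mean of $\wp$ along horizontal lines. The function $L$ is odd and $2\pi$-periodic, and
\begin{equation}\label{eq:L}
L'=-2(\wp-E_*),\qquad L(\alpha+2\pi\tau)=L(\alpha)-2i .
\end{equation}
For rectangular $\tau$ the function $\wp$ oscillates between the roots $e_3<e_2$ of $\Delta$ on the line $\Im z=\pi\lambda$, so $e_3<E_*<e_2<e_1$. In the trigonometric case $e_3=E_*=e_2<e_1$.

A \emph{datum} is a pair $(\tau,E)$ with $E\in\R$. Writing $E=\wp(\alpha)$, the equation
\begin{equation}\label{eq:lame}
y''=qy,\qquad q=2\wp(z)+E,
\end{equation}
has Hermite's solutions~\cite[Ch.~23]{WW}
\begin{equation}\label{eq:hermite}
y_\pm(z)=\frac{\vartheta_1(\frac{z\pm\alpha}2)}{\vartheta_1(\frac z2)}\,e^{\mp L(\alpha)z/2},\qquad y_\pm(z+2\pi)=e^{\mp\pi L(\alpha)}y_\pm(z).
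\end{equation}
They are independent when $\Delta(E)=\wp'(\alpha)^2\neq0$, and $y_+y_-$ is a constant multiple of $\wp-E$.

\section{Isothermic surfaces with one family of spherical curvature lines: local theory}
\label{sec:local}

Throughout this section the $u$-curves are the spherical ones. We first move them into a single sphere, where they form a holomorphic family. We then run the construction backwards, starting from the Lam\'e equation.

\subsection{Structure equations}

Let $N$ be a unit vector field orthogonal to $\psi,\psi_u,\psi_v,\psi_{uu}$. By \eqref{eq:moutard}, $N_u$ is orthogonal to $\psi,\psi_u,\psi_v,N$. So we can define functions $\nu$ and $\chi$ by
\[
N_u=\nu\psi,\qquad \chi=\ip{\psi_{uu},\psi_{uu}} .
\]
Call a value $v$ \emph{singular} if $\mu$, $\nu$, and $\mu_v$ all vanish identically on its $u$-curve, and \emph{regular} otherwise.

\begin{lemma}\label{lem:spheres}
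Suppose that every $u$-curve of an isothermic $\psi$ lies in a sphere.
\begin{enumerate}
\item On an interval of regular values, the $u$-curves that are circles are isolated. There are smooth functions $a(v),b(v)$ with $a^2+b^2=1$ such that $s=b\psi_v+aN$ is independent of $u$.
\item At a singular value, $\chi$ is independent of $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
A sphere containing a $u$-curve is orthogonal to $\psi,\psi_u,\psi_{uu}$, so it has the form $b\psi_v+aN$. This vector is independent of $u$ exactly when $a$ and $b$ are, and
\begin{equation}\label{eq:spherical}
b\mu+a\nu=0 .
\end{equation}
So the curve is a circle exactly when $\mu$ and $\nu$ vanish on it. Otherwise $(a,b)$ is unique up to sign.

Let $v_1$ be regular. If $(\mu,\nu)(u_0,v_1)\neq0$ for some $u_0$, normalize the vector $(\mu,-\nu)(u_0,v)$. If not, choose $u_0$ with $\mu_v(u_0,v_1)\ne0$ and normalize $(\mu,-\nu)(u_0,v)/(v-v_1)$. Either way we get a smooth $(a,b)$ near $v_1$, and no other circles nearby. These local choices agree up to sign, which proves the first claim.

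At a singular value the vectors $\psi_v$, $N$, $\psi_{vv}$ are constant along the curve. Hence $\psi_{uuu}$ is a combination of $\psi,\psi_u,\psi_{uu}$, and it is orthogonal to $\psi$ and $\psi_{vv}$. Since $\ip{\psi,\psi_{uu}}=\ip{\psi,\psi_{vv}}=-1$, it is a multiple of $\psi_u$. Thus $\chi_u=2\ip{\psi_{uuu},\psi_{uu}}=0$.
\end{proof}

\subsection{Unfolding the spheres}

\begin{lemma}\label{lem:unfold}
On an interval of regular values, and for a suitable sign of $N$, there are maps $F(v)\in\mathrm{SO}_0(4,1)$, $\tilde m(v)\in\Herm$, $w(v)\in\R$, and $y(u,v)\in\C^2$ with $\det(y,y_u)=1$ such that
\begin{equation}\label{eq:unfold}
\psi=F(yy^*),\qquad w'=a,\qquad y_v=iw'y_u,\qquad F^{-1}F'=\tilde m\wedge\e,\qquad \ip{yy^*,\tilde m}=b .
\end{equation}
The potential $q(u,v)$ of $y$ satisfies
\begin{equation}\label{eq:invariants}
\chi=-4\Re q,\qquad \mu=-2a\Im q,\qquad \nu=2b\Im q .
\end{equation}
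\end{lemma}
\begin{proof}
Solve $F'=(s\wedge s')F$ with $F\e=s$ at one point. Then $F\e=s$ everywhere, so $F^{-1}\psi$ lies in $\Herm$ and can be written as $yy^*$. Put $\tilde m=-F^{-1}s'$. Since $\ip{\psi,s'}=-\ip{\psi_v,s}=-b$, the last two equations of \eqref{eq:unfold} hold, and
\[
F\,(yy^*)_v=\psi_v-bs=a(a\psi_v-bN).
\]
The unit vector $a\psi_v-bN$ is orthogonal to $s,\psi,\psi_u,\psi_{uu}$, so it equals $\pm F\Xi$. Changing the signs of both $N$ and $a$ if necessary, we take the plus sign. Then $(yy^*)_v=a\Xi$, which means $y_v=iay_u+i\varphi y$ with $\varphi$ real. Differentiating $\det(y,y_u)=1$ gives $\varphi=0$.

Finally, $a\mu-b\nu=-2\Im q$ by \eqref{eq:frame}. Together with \eqref{eq:spherical} and \eqref{eq:frame} this gives \eqref{eq:invariants}.
\end{proof}

The last equation of \eqref{eq:unfold} is a strong condition on the curve. The next lemma expresses it by a Miura transformation.

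\begin{lemma}\label{lem:miura}
A unit speed curve $\Psi$ admits a constant $m\in\Herm$ with $\ip{\Psi,m}=1$ if and only if
\begin{equation}\label{eq:miura}
q=ik_u-k^2+C
\end{equation}
for a real function $k$ and a real constant $C$. In that case
\begin{equation}\label{eq:m}
m=4\Re q\,\Psi-\Psi_{uu}-2k\,\Xi,\qquad \ip{\Xi,m}=-2k,\qquad \ip{m,m}=4C .
\end{equation}
\end{lemma}
\begin{proof}
The vectors whose products with $\Psi,\Psi_u,\Psi_{uu}$ are $1,0,0$ are those in \eqref{eq:m}, with $k$ arbitrary. By \eqref{eq:frame},
\[
m_u=(2\Re q_u+4k\Im q)\Psi+2(\Im q-k_u)\Xi,\qquad \ip{m,m}=4(\Re q+k^2).
\]
So $m_u=0$ exactly when $\Im q=k_u$ and $\Re q+k^2$ is constant.
\end{proof}

\subsection{Immersion formulas}

Fix a datum. Let $y$ be a $\C^2$-valued solution of \eqref{eq:lame} on $\R+iI$ with $\det(y,y')=1$, and put $\Psi(u,w)=yy^*$. The curve $\Psi(\cdot,w)$ is a circle exactly when $2iw\in\Lambda$. This happens only for rectangular $\tau$, at $w_*=\pi\lambda$. Set $\varsigma(w)=w-w_*$ in that case. In the other cases set $\varsigma=1$ and ignore all conditions involving $w_*$.

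\begin{proposition}\label{prop:m}
For $w\neq w_*$ there is a unique $m(w)\in\Herm$ with $\ip{\Psi(u,w),m(w)}=1$ for all $u$. The map $\hat m=\varsigma m$ is real analytic and nowhere zero on $I$. Moreover,
\begin{equation}\label{eq:mode}
\ip{m,m}=4\big(E-\wp(2iw)\big),\qquad m''=-4q(2iw)\,m .
\end{equation}
The vectors $m,m'$ span a fixed plane $\Pi\subset\Herm$, and their Gram determinant is $16\Delta(E)$.
\end{proposition}
\begin{proof}
Define the real function $k$ by $ik=\zeta(\bar z)-\zeta(z)+\zeta(2iw)$. The addition theorem for $\zeta$ gives $-k^2=\wp(z)+\wp(\bar z)+\wp(2iw)$. So \eqref{eq:miura} holds with $C=E-\wp(2iw)$. Uniqueness holds because the curve spans $\Herm$. At $w_*$ the function $k$ has a simple pole, so \eqref{eq:m} gives the claim about $\hat m$.

Differentiating $\ip{\Psi,m}=1$ and $\ip{\Psi_w,m}=-2k$ and using \eqref{eq:holframe}, we find
\[
\ip{\Psi,m'}=2k,\qquad \ip{\Psi,m''}=4k_w-4\Re q=-4q(2iw).
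\]
This proves \eqref{eq:mode}. Since $k$ is not constant in $u$, the vectors $m,m'$ are independent, and by \eqref{eq:mode} their span is fixed. Differentiating $\ip{m,m}$ twice gives $\ip{m,m'}=-4i\wp'$ and $\ip{m',m'}=16(\wp^2+E\wp+E^2)-4g_2$, with $\wp$ evaluated at $2iw$. The Gram determinant follows.
\end{proof}

Put $V=\Pi\oplus\R\e$, and let $G$ be the connected group with Lie algebra $\mathfrak g=\wedge^2V$. It fixes $V^\perp$ pointwise. For $\Delta(E)>0$, $=0$, $<0$ the plane $V^\perp$ is Lorentzian, degenerate, spacelike, and $G$ is $\mathrm{SO}(3)$, $\mathrm{SE}(2)$, $\mathrm{SO}_0(2,1)$, respectively.

\begin{definition}
A \emph{profile} is a pair of smooth functions $w:\R\to I$ and $\beta:\R\to\R$ such that $w'^2+b^2=1$, where $b=\varsigma(w)\beta$. Its \emph{Lam\'e surface} is
\begin{equation}\label{eq:surface}
\psi(u,v)=F(v)\Psi(u,w(v)),\qquad F'=\beta\,F\,\big(\hat m(w)\wedge\e\big),\qquad F(0)=1 .
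\end{equation}
\end{definition}

Let $\M\in\mathrm{SL}_2(\C)$ be the monodromy, $y(z+2\pi)=\M y(z)$. We let it act on $\R^{4,1}$, fixing $\e$.

\begin{proposition}\label{prop:surface}
A Lam\'e surface is isothermic, and its $u$-curves lie in the spheres $F(v)\e\in V$. The monodromy $\M$ and a further M\"obius transformation $R$ fix $V$ pointwise and satisfy
\[
\psi(u+2\pi,v)=\M\psi(u,v),\qquad \psi(-u,v)=R\psi(u,v).
\]
\end{proposition}
\begin{proof}
We have $\psi_u=F\Psi_u$ and $\psi_v=F(w'\Xi+b\e)$. These are orthonormal, and $\psi_{uv}=-2w'\Im q\,\psi$.

Since $q(-\bar z)=\overline{q(z)}$, the function $i\,\overline{y(-\bar z)}$ is another solution of \eqref{eq:lame} with Wronskian one. Hence $\Psi(-u,w)=R\Psi(u,w)$ for a Lorentz transformation $R$ of $\Herm$. Extend it by $R\e=\e$. By uniqueness of $m(w)$, both $R$ and $\M$ fix $\Pi$ pointwise, so they commute with $F$.
\end{proof}

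\section{Isothermic surfaces with one family of closed spherical curvature lines: global theory}
\label{sec:global}

We first find the data whose curves close, and show that their Lam\'e surfaces account for all cylinders. We then close the cylinders into tori.

\subsection{Classification of cylinders}

Call a datum \emph{closed} if $\M^n=\pm1$ for some $n\geq1$, and let $n$ denote the least such integer. The $u$-curves then have minimal period $2\pi n$. If $\Delta(E)<0$, we can take $\alpha=it$ or $\alpha=\pi+it$ with $t>0$ minimal. Then $L(\alpha)$ is imaginary, and we define the \emph{rotation number} $\rho=iL(\alpha)$.

We use the following fact from \cite[Lemma 8]{BHS}. The constant $\vartheta_2''(0\,|\,\frac12+i\lambda)$ vanishes for exactly one $\lambda=\lambda_0\approx0.3547$, and for $\lambda<\lambda_0$ the function $\vartheta_2'$ has a zero in $(0,\pi/4)$.

\begin{lemma}\label{lem:closed}
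The closed data are the following.
\begin{enumerate}
\item (Hyperbolic) $\tau$ is rhombic with $\lambda<\lambda_0$, and $E=\wp(\alpha)$ for the unique zero $\alpha\in(0,\pi)$ of $L$. Here $\Delta(E)>0$, $E\neq E_*$, and $n=1$.
\item (Parabolic) $\tau$ is rhombic with $\lambda=\lambda_0$, and $E=e_1=E_*$. Here $\Delta(E)=0$ and $n=1$.
\item (Elliptic) $\tau$ is arbitrary, $\Delta(E)<0$, and $\rho$ is rational. Here $n$ is the denominator of $\rho$.
\end{enumerate}
For rectangular and trigonometric $\tau$, the function $\rho$ maps $(-\infty,e_3)$ bijectively to $(1,\infty)$ and $(e_2,e_1)$ bijectively to $(0,1)$. For rhombic $\tau$ it is defined on $(-\infty,e_1)$ and tends to $\infty$ and $2$ at the two ends. Finally, $\Delta(E_*)<0$ exactly when $\tau$ is rhombic with $\lambda>\lambda_0$.
\end{lemma}
\begin{proof}
By \eqref{eq:L}, $L$ is real and strictly convex on $(0,\pi]$, with $L(0+)=\infty$ and $L(\pi)=0$. So it has a zero in $(0,\pi)$ exactly when $L'(\pi)=2(E_*-e_1)$ is positive. This zero is unique, and $L'<0$ there. For rectangular and trigonometric $\tau$ we have $L'(\pi)<0$. For rhombic $\tau$, we have $L'(\pi)=\vartheta_2''(0)/2\vartheta_2(0)$, which tends to $-\frac12$ as $\lambda\to\infty$. By the quoted fact, $E_*-e_1$ therefore has the sign of $\lambda_0-\lambda$. This also proves the last claim.

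Let $\Delta(E)>0$. By \eqref{eq:hermite}, closing requires $\Re L(\alpha)=0$. If $E>e_1$, then $\alpha\in(0,\pi)$ and we get the hyperbolic data. Otherwise $\tau$ is rectangular and $\alpha\in\pi\tau+(0,\pi)$. On this segment $L+i$ is real, strictly concave, and zero at both ends. So there are no further closed data.

Let $\Delta(E)=0$. Then $y_1=\sqrt{\wp-E}$ is a solution, periodic up to sign, and $y_1\int y_1^{-2}dz$ is a second one. So the datum is closed exactly when $y_1^{-2}$ has mean zero. If $E$ is a simple root of $\Delta$, then $y_1^{-2}$ is a nonzero multiple of a translate of $\wp-E$, and the condition is $E=E_*$. This gives the parabolic datum. At the trigonometric double root, $y_1^{-2}=4\sin^2\frac z2$ has nonzero mean.

Let $\Delta(E)<0$. Then $\M$ has eigenvalues $e^{\pm i\pi\rho}$ and is diagonalizable, which gives the elliptic data. By \eqref{eq:L},
\begin{equation}\label{eq:rho}
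d\rho/dt=2(E-E_*).
\end{equation}
The ranges follow from $L(\alpha)\sim2/\alpha$ at zero, $L(\pi)=0$, $L(\pi\tau)=L(\pi+\pi\tau)=-i$, and $L(2\pi\tau-\pi)=-2i$.
\end{proof}

\begin{theorem}\label{thm:cylinders}
Let $\psi:\R^2\to\mathcal L$ be smooth, isothermic, and periodic in $u$, and let each $u$-curve lie in a sphere. Suppose that $\mu\not\equiv0$ and that the whole surface does not lie in a sphere. Then, up to a M\"obius transformation and a similarity of the $(u,v)$-plane, $\psi$ is a Lam\'e surface with a closed datum and nonconstant $w$.
\end{theorem}
\begin{proof}
\emph{There are no singular values.} Choose $v_0$ with $\mu(\cdot,v_0)\not\equiv0$, and apply Lemma~\ref{lem:unfold} on the maximal interval $J\ni v_0$ of regular values. Both $y$ and $q$ are periodic in $u$, and they satisfy $y_v=iw'y_u$ and $q_v=iw'q_u$. So their Fourier coefficients of frequency $\kappa$ evolve by
\begin{equation}\label{eq:fourier}
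c_\kappa(v)=c_\kappa(v_0)\,e^{-\kappa(w(v)-w(v_0))}.
\end{equation}
Suppose that $J$ has a finite endpoint. By Lemma~\ref{lem:spheres} and \eqref{eq:invariants}, $q$ tends uniformly to a real constant there, while $w$ stays bounded. Then \eqref{eq:fourier} shows that $q$ is a real constant on all of $\R\times J$. This contradicts $\mu\not\equiv0$, so $J=\R$.

By \eqref{eq:invariants}, $w$ is not constant. By \eqref{eq:fourier}, $y$ and $q$ are functions of $z=u+iw(v)$. They are continuous on the strip $\R+iw(\R)$ and holomorphic in its interior.

\emph{The potential is a Lam\'e potential.} If $b\equiv0$, then $\tilde m$ vanishes on every noncircular curve, so $s$ is constant. This is excluded. As $a\not\equiv0$ and $a^2+b^2=1$, there is an interval on which $ab\ne0$. There we use $w$ as a coordinate and apply Lemma~\ref{lem:miura} to $m=\tilde m/b$. We get \eqref{eq:miura} with smooth $C(w)$ and with $k(u,w)$ periodic in $u$. In particular $q$ is not constant, for otherwise $\Im q=k_u$ would vanish.

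The equation $q_w=iq_u$ reads
\[
k_{uw}=-2kk_u,\qquad k_{uu}=2kk_w-C' .
\]
Fix $w$. Integrating in $u$, we find real constants $c_1,c_2$ with
\[
k_w=c_1-k^2,\qquad k_{uu}=-2k^3+2c_1k-C',\qquad k_u^2=-k^4+2c_1k^2-2C'k+c_2 .
\]
Substitution shows that $r=q-C=ik_u-k^2$ satisfies $r_{uu}=3r^2+2c_1r+c_2$. Hence
\[
r_u^2=2r^3+2c_1r^2+2c_2r+c_3 .
\]
At a critical point of $k$ the value $r$ is real and $r_u$ is imaginary, so $c_3$ is real. Therefore $q(z)=2\wp(z-z_0)+E$, where $E$ is real and $\wp$ is a possibly degenerate Weierstrass function with real invariants. It has a real period, so after scaling it is rectangular, rhombic, or trigonometric. The strip contains no pole. Translating $z$, and replacing $z$ by $-z$ if necessary, we arrange that $z_0=0$ and $w(\R)\subset I$.

\emph{The frame.} By Proposition~\ref{prop:m}, $\tilde m=b\,m(w)$ wherever $w\neq w_*$. The remaining values of $v$ give circles, so they are isolated. As $\hat m\neq0$, we get $\tilde m=\beta\hat m(w)$ with $\beta$ smooth and $b=\varsigma(w)\beta$. A M\"obius transformation makes $F(0)=1$. The datum is closed because $y$ is periodic up to sign.
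\end{proof}

\subsection{Closing the cylinders into tori}

\begin{definition}
A \emph{Lam\'e torus} is a Lam\'e surface with a closed datum whose profile has a period $\V>0$, has nonconstant $w$, and satisfies $F(\V)=1$.
\end{definition}

A Lam\'e torus has the periods $(2\pi n,0)$ and $(0,\V)$. It has $\mu\not\equiv0$, so it is not a M\"obius image of a torus of revolution.

\begin{theorem}\label{thm:tori}
Every smooth isothermic torus whose $u$-curves lie in spheres is, up to a M\"obius transformation and a similarity of the $(u,v)$-plane, a torus of revolution or a Lam\'e torus.

The lattice of all periods of a Lam\'e torus is rectangular or rhombic. Its spheres have a common point if and only if its datum is hyperbolic or parabolic.
\end{theorem}
\begin{proof}
An immersed torus does not lie in a sphere, so its $u$-curves are not dense in it. Hence $\psi$ is periodic in $u$. By Lemma~\ref{lem:revolution} and Theorem~\ref{thm:cylinders} we may assume that $\psi$ is a Lam\'e surface with a closed datum and nonconstant $w$.

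By Proposition~\ref{prop:surface}, the period lattice is invariant under $(u,v)\mapsto(-u,v)$. So it is rectangular or rhombic, and it contains a vector $(0,\V)$ with $\V>0$. This translation preserves $s=F\e$ up to sign. After doubling $\V$ it preserves $s$.

From $F'=(s\wedge s')F$ we get $F(v+\V)=F(v)F(\V)$, where $F(\V)$ fixes $\e$. Thus
\[
F(\V)\Psi(u,w(v+\V))=\Psi(u,w(v)).
\]
The two curves have the same potential, so $w(v+\V)=w(v)$. Then $F(\V)$ fixes a noncircular curve pointwise, so $F(\V)=1$. It follows that $\beta$ is periodic too.

There are values of $v$ with $w\ne w_*$ and $bw'\neq0$. At such a value $s,s',s''$ span $F\operatorname{span}(\e,m,m')=V$. So the spheres have a common point exactly when $V^\perp$ contains a null vector, that is, when $\Delta(E)\geq0$.
\end{proof}

\begin{remark}
Sending the common point to infinity gives the planar tori. For a hyperbolic datum put $\omega=(\pi-\alpha)/2$. Then $\vartheta_2'(\omega)=0$, and $y_+/y_-$ is a constant multiple of the curve $\gamma$ of \cite[Theorem 5]{BHS}, after a shift of $u$. Our $w$ is the reparametrization function of that paper. The parabolic datum is its limit case $\omega=0$.
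\end{remark}

\subsection{Existence of tori that close after one period}

The equation for $(w,F)$ is a control system. We state the closing lemma for a general group, since we use it again for Bonnet pairs.

\begin{lemma}\label{lem:control}
Let $K$ be a connected matrix Lie group, and let $A$ be a real analytic map from an open interval $I'$ to its Lie algebra, whose values generate this algebra. Fix $w_0\in I'$ and $\V>0$. There are $d\in\mathbb N$ and $\varepsilon>0$ with the following property.

For every real analytic $\V$-periodic function $\phi_1$ with $\|\phi_1\|_{L^1[0,\V]}<\varepsilon$ there is a $\V$-periodic trigonometric polynomial $\phi_0$ of degree at most $d$ such that, for $\phi=\phi_0+\phi_1$, the solution of
\begin{equation}\label{eq:control}
w'=\cos\phi,\qquad g'=\sin\phi\;gA(w),\qquad (w,g)(0)=(w_0,1)
\end{equation}
stays in $I'\times K$ and is $\V$-periodic, and $w$ has minimal period $\V$.
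\end{lemma}
\begin{proof}
Consider the vector fields $X=\partial_w$ and $Y=gA(w)$ on $I'\times K$, a manifold of dimension $r$, say. We have $\operatorname{ad}_X^jY=gA^{(j)}(w)$. By analyticity, the derivatives of $A$ at any point span the same space as all values of $A$. So $X$ and $Y$ are bracket generating.

Choose $0<\delta<\V/8$ with $[w_0-\delta,w_0+\delta]\subset I'$. By Krener's lemma~\cite{Krener} (see \cite[Ch.~8]{AS}), there are $Z_1,\dots,Z_r\in\{X,Y\}$ and positive times $t^0_j$ with $\sum t_j^0<\delta$ such that
\[
t\mapsto e^{t_rZ_r}\circ\dots\circ e^{t_1Z_1}(w_0,1)
\]
is a local diffeomorphism at $t^0$. For $t$ in a small closed ball $\mathcal B$ about $t^0$, we define a path in four stages:
\begin{itemize}
\item follow $Z_1,\dots,Z_r$ for the times $t_1,\dots,t_r$;
\item follow $-Z_r,\dots,-Z_1$ for the times $t_r^0,\dots,t_1^0$;
\item follow $X$ and then $-X$, for time $\delta$ each;
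\item follow $Y$ and then $-Y$, for equal times that make the total duration $\V$.
\end{itemize}
This path solves \eqref{eq:control} for a step function $\phi^t$, which depends continuously on $t$ in $L^1$. Its endpoint defines a diffeomorphism from $\mathcal B$ onto a neighborhood of $(w_0,1)$, taking $t^0$ to $(w_0,1)$.

Replace $\phi^t$ by its Fej\'er mean of order $d$ plus $\phi_1$. For large $d$ and small $\varepsilon$ this change is small in $L^1$, uniformly on $\mathcal B$. By Gronwall's inequality the solutions change uniformly little. By invariance of the degree, the new endpoint map still takes the value $(w_0,1)$. The corresponding solution is $\V$-periodic.

For the step function $\phi^{t^0}$, the function $w$ attains its maximum at just one point of $\R/\V\Z$. So if $\mathcal B$ and the change are small, all maxima of the new $w$ lie in an arc shorter than $\V/2$. Hence $w$ has no smaller period.
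\end{proof}

\begin{theorem}\label{thm:existence}
For every closed datum and every $\V>0$ there are real analytic Lam\'e tori such that $w$ has minimal period $\V$ and $F(\V)=1$. They depend on an arbitrary small real analytic function. Their period lattice is exactly $2\pi n\Z\times\V\Z$.

In particular, the first case of \cite[Theorem 7]{BHS} occurs for every $\lambda<\lambda_0$, with any prescribed minimal period.
\end{theorem}
\begin{proof}
The elements $m\wedge\e$, $m'\wedge\e$ and their bracket $\pm m\wedge m'$ span $\mathfrak g$. Apply Lemma~\ref{lem:control} with $K=G$, $A=m\wedge\e$, and $I'=(0,\pi\lambda)$, and put $b=\sin\phi$.

Suppose that $\psi(u+u_0,v+v_0)=S\psi(u,v)$ for a M\"obius transformation $S$. By \eqref{eq:invariants}, the translation preserves $\Re q$ and $(\Im q)^2$. So for each $v$, with one choice of sign,
\[
u_0+i\big(w(v+v_0)\mp w(v)\big)\in\Lambda .
\]
Since $0<w<\pi\lambda$, this forces $w(v+v_0)=w(v)$ and $u_0\in2\pi\Z$. Thus
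\begin{equation}\label{eq:translations}
v_0\in\V\Z,\qquad u_0\in2\pi\Z,\qquad S=\M^{u_0/2\pi}.
\end{equation}
Taking $S=1$ gives the period lattice.
\end{proof}

\subsection{Embedded tori}

\begin{theorem}\label{thm:embeddedtori}
No Lam\'e torus with a hyperbolic or parabolic datum is embedded. A closed datum with rectangular or trigonometric $\tau$ has an embedded Lam\'e torus if and only if $\rho=1/n$ with $n\geq2$.
\end{theorem}
\begin{proof}
On an embedded torus the $u$-curves are simple. For $w\neq w_*$ the function $\Im\wp(u+iw)$ vanishes only at $u\in\pi\Z$, so the closed curve has $2n$ vertices. The four vertex theorem gives $n\geq2$, which proves the first claim.

Now let $\tau$ be rectangular or trigonometric, and let $t=\Im\alpha\in(0,\pi\lambda)$. By \eqref{eq:hermite},
\[
\gamma=\frac{y_+}{y_-}=\frac{\vartheta_1(\frac{z+\alpha}2)}{\vartheta_1(\frac{z-\alpha}2)}\,e^{i\rho z},\qquad \frac{\gamma'}{\gamma}=\frac{\mathrm{const}}{\wp-E}.
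\]
Call $t<w<2\pi\lambda-t$ the middle zone. There $z\pm\alpha$ both lie in the strip $\R+iI$, where $\vartheta_1(\frac{\cdot}{2})$ has no zeros. So $\gamma$ winds $n\rho$ times about the origin. The function $\wp-E$ is real and nonzero on the line $w=w_*$, or tends to a nonzero constant as $w\to\infty$. So it has winding number zero on the lines of the middle zone. On the lines beyond the zeros that bound this zone, it winds once per period.

A simple closed curve with rotational symmetry of order $n\geq2$ avoids $0$ and $\infty$ and encloses $0$. Its winding and turning numbers both equal $1$, or both equal $-1$. Then $\gamma'/\gamma$ has winding number zero, so $w$ is in the middle zone and $n\rho=1$.

Conversely, let $\rho=1/n$ with $n\ge2$. On the line $w=w_*$, or in the limit $w\to\infty$, the function $\gamma'/\gamma$ has constant argument and mean $i\rho$. So there is $w_0\neq w_*$ for which $\arg\gamma$ increases strictly, by $2\pi$ in total, and the curve is simple. Since $\wp(2iw_0)\leq e_3<E$, the vector $m(w_0)$ is spacelike. The profile $w=w_0$, $b=1$ therefore gives an embedded torus of revolution.

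To perturb it, let $A=m\wedge\e$ and consider
\[
F_x=c_0FA(w),\qquad w=w_0+c_1\cos x+c_2\sin x+\delta(\cos2x+\cos3x).
\]
At $(c_0,c_1,c_2,\delta)=(|m(w_0)|^{-1},0,0,0)$ we have $F(2\pi)=1$. The derivatives of $F(2\pi)$ in $c_0,c_1,c_2$ are nonzero multiples of
\[
A(w_0),\qquad \int_0^{2\pi}\cos x\,\Ad_{F}A'(w_0)\,dx,\qquad \int_0^{2\pi}\sin x\,\Ad_{F}A'(w_0)\,dx .
\]
They span $\mathfrak g$, because $\Ad_{F(x)}$ rotates $A(w_0)^\perp$ through the angle $x$ and $A'(w_0)$ is not parallel to $A(w_0)$. By the implicit function theorem we can keep $F(2\pi)=1$ for small $\delta\neq0$. With $dv=(w_x^2+c_0^2)^{1/2}dx$ we obtain a Lam\'e torus. It is $C^1$-close to an embedding, so it is embedded.
\end{proof}

\section{Compact Bonnet pairs from isothermic tori with one family of spherical curvature lines}
\label{sec:bonnet}

Identify $\R^3$ with the imaginary quaternions. Let $f$ be isothermic, with Christoffel dual $df^*=e^{-2h}(f_udu-f_vdv)$. Kamberov, Pedit, and Pinkall~\cite{KPP} showed that the forms
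\begin{equation}\label{eq:kpp}
df^\pm=(1\mp f)\,df^*\,(1\pm f)
\end{equation}
are closed and that $f^\pm$ is a Bonnet pair. Their real parameter is absorbed here by scaling $f$. We say that an isothermic torus \emph{yields a compact Bonnet pair} if both forms are exact on the torus for one of its M\"obius images $f$ in $\R^3$.

\subsection{The periods}

By \eqref{eq:moutard} the form $\eta=\psi\wedge(\psi_udu-\psi_vdv)$ is closed. From \eqref{eq:lift} and \eqref{eq:kpp} we compute
\[
\eta\equiv f\wedge df^*+\tfrac12\,o\wedge\theta \pmod{p\wedge\R^{4,1}},\qquad df^\pm=\theta\pm2\,df^*\times f,
\]
where $\theta=(1-|f|^2)df^*+2\ip{f,df^*}f$. Given $p$, we can choose $o$ so that the point at infinity is not on the torus. So a torus yields a compact Bonnet pair exactly when there is a timelike $p$ such that all periods of $\eta$ lie in $p\wedge\R^{4,1}$.

A torus of revolution fails this test, since the period along a circle of revolution is a nonzero infinitesimal rotation. For a Lam\'e torus, let $P$ and $Q$ be the periods along $(2\pi n,0)$ and $(0,\V)$.

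\begin{lemma}\label{lem:P}
The period $P$ lies in $\wedge^2V^\perp$. It vanishes if and only if the datum is elliptic with $E=E_*$.
\end{lemma}
\begin{proof}
We have $P=\int_0^{2\pi n}\Psi\wedge\Psi_u\,du$. This is independent of $w$, since $\Psi\wedge(\Psi_udu-\Psi_wdw)$ is closed. As $(\Psi\wedge\Psi_u)m=\Psi_u$, the bivector $P$ annihilates every $m(w)$ as well as $\e$. This is the first claim.

Now vary $E$ near its given value $E_0$, keeping the initial values of $Y=(y,y')$ fixed. The matrix $(\partial_EY\,Y^{-1})'$ maps $y$ to $0$ and $y'$ to $y$. It acts on $\Herm$ as $-2\Psi\wedge\Psi_u$. So $\partial_E(\M^n)\M^{-n}$ acts as $-2P$. Let $\M^n(E_0)=\epsilon=\pm1$, and let $L_0$ be the value of $L$ at $E_0$. By \eqref{eq:hermite},
\begin{equation}\label{eq:det}
\det(\epsilon\M^n-1)=2-2\cosh\big(n\pi(L-L_0)\big).
\end{equation}

If $\Delta(E_0)\neq0$, then $dL/dE=-2(E-E_*)/\wp'(\alpha)$, and \eqref{eq:det} gives
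\[
\det\partial_E(\M^n)=-4n^2\pi^2(E_0-E_*)^2/\Delta(E_0).
\]
A nonzero element of $\wedge^2V^\perp$ is a boost or a rotation, so its $2\times2$ matrix has nonzero determinant. Hence $P=0$ exactly when $E_0=E_*$. By Lemma~\ref{lem:closed} this excludes the hyperbolic data.

For the parabolic datum, $L$ vanishes to third order at $\alpha=\pi$. So the right side of \eqref{eq:det} vanishes to order exactly three in $E-E_0$. If $P$ were zero, the left side would vanish to order at least four.
\end{proof}

\begin{lemma}\label{lem:rhostar}
For rhombic $\tau$ with $\lambda>\lambda_0$, let $\rho_*(\lambda)$ be the rotation number at $E=E_*$. Then $\rho_*$ maps $(\lambda_0,\infty)$ onto $(1,2)$, and it is rational on a countable dense set.
\end{lemma}
\begin{proof}
By \eqref{eq:rho}, $\rho_*$ is the minimum of $\rho$ on $(-\infty,e_1)$. So $\rho_*<2$, and $\rho_*\to2$ as $\lambda\to\lambda_0$. Put $\alpha=2ix$ and $\ell=\pi\lambda$, so that $0<x<\ell$. The symmetrically summed series $L(\alpha)=\sum_{j\in\Z}\cot(\frac\alpha2+j\pi\tau)$ gives
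\begin{align*}
\rho-1={}&\sum_{j\geq0}\big[\coth(2j\ell+x)-\coth((2j+2)\ell-x)\big]\\
&+\sum_{j\geq0}\big[\tanh((2j+1)\ell+x)-\tanh((2j+1)\ell-x)\big].
\end{align*}
Every term is positive, and for $x=\ell/2$ the total tends to zero as $\ell\to\infty$. So $\rho_*>1$, and $\rho_*\to1$ as $\lambda\to\infty$. Since $\rho_*$ is real analytic and nonconstant, the claims follow.
\end{proof}

\begin{lemma}\label{lem:Q}
Let the datum be hyperbolic, or elliptic with $E=E_*$. There is a real analytic map $\xi:I\to\Pi$ with $\ip{\xi,m}=1$ such that every Lam\'e torus with this datum has
\[
Q=-\int_0^{\V}b\,\Ad_F\big(\xi(w)\wedge\e\big)\,dv .
\]
\end{lemma}
\begin{proof}
We split $Q$ according to $\R^{4,1}=V\oplus V^\perp$ and first show that its mixed part vanishes. In the hyperbolic case, $[\eta\wedge\eta]=0$ and the Riemann bilinear relation give $[P,Q]=0$. As $P$ is a nonzero boost of $V^\perp$, the mixed part is zero. In the elliptic case $Q$ is invariant under $\M$, which fixes $V$ and rotates $V^\perp$ through $2\pi\rho_*$. This rotation is nontrivial by Lemma~\ref{lem:rhostar}, so again the mixed part is zero.

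For the other parts we integrate along $u=0$, where
\[
\eta(\partial_v)=-\Ad_F\big(w'\,\Psi\wedge\Psi_w+b\,\Psi\wedge\e\big).
\]
The part in $\wedge^2V^\perp$ is $w'$ times a function of $w$, so it integrates to zero. Let $B(w)$ be a primitive of the $\wedge^2\Pi$-part of $\Psi\wedge\Psi_w$, and let $\Psi^\Pi$ be the projection of $\Psi$ to $\Pi$. Since
\[
(\Ad_FB)'=\Ad_F\big(w'B'-b\,(Bm)\wedge\e\big),
\]
the part in $\wedge^2V$ is $-(\Ad_FB)'-b\Ad_F(\xi\wedge\e)$ with $\xi=\Psi^\Pi+Bm$. The first term integrates to zero. Finally, $\ip{\xi,m}=\ip{\Psi,m}=1$ because $B$ is skew.
\end{proof}

\subsection{Classification of the data}

\begin{theorem}\label{thm:bonnet}
Suppose that an isothermic torus with one family of spherical curvature lines yields a compact Bonnet pair. Then it is a Lam\'e torus with rhombic $\tau$, and one of the following holds.
\begin{enumerate}
\item $\lambda<\lambda_0$ and the datum is hyperbolic.
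\item $\lambda>\lambda_0$, $E=E_*$, and $\rho_*(\lambda)$ is rational.
\end{enumerate}
Conversely, for each of these data and each $\V>0$ there are Lam\'e tori that yield real analytic Bonnet pairs on $\R^2/(2\pi n\Z\times\V\Z)$. They depend on an arbitrary small real analytic function, and $f^+$ and $f^-$ have no further common period.
\end{theorem}
\begin{proof}
If $P\neq0$ lies in $p\wedge\R^{4,1}$, then $p\in V^\perp$ by Lemma~\ref{lem:P}. So $V^\perp$ is Lorentzian and the datum is hyperbolic. If $P=0$, Lemmas~\ref{lem:P} and~\ref{lem:closed} give the second case.

For the converse it suffices to achieve $F(\V)=1$ and $Q=0$. We can then take any timelike $p\in V^\perp$ in the first case, and any timelike $p$ in the second. Let $K=G\ltimes\mathfrak g$, with product $(F_1,T_1)(F_2,T_2)=(F_1F_2,\,T_1+\Ad_{F_1}T_2)$, and put
\[
A(w)=\big(m(w)\wedge\e,\ \xi(w)\wedge\e\big).
\]
By Lemma~\ref{lem:Q}, the solution of \eqref{eq:control} ends at $(F(\V),-Q)$.

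The subalgebra generated by the values of $A$ on $(0,\pi\lambda)$ projects onto the simple Lie algebra $\mathfrak g$. Its intersection with $0\times\mathfrak g$ is an ideal of $\mathfrak g$. So the subalgebra is either everything or the graph of a derivation of $\mathfrak g$. A derivation is skew for the Killing form, which would give $\ip{\xi,m}=0$. Thus $A$ generates, and Lemma~\ref{lem:control} with $I'=(0,\pi\lambda)$ provides the tori.

By \eqref{eq:kpp},
\begin{equation}\label{eq:g}
df^-=\bar g\,df^+g,\qquad g=(1+f)^{-1}(1-f),\qquad |g|=1 .
\end{equation}
A common period of $f^\pm$ preserves $g$ up to sign, so it takes $f$ to $f$ or to $f^{-1}$. The M\"obius transformation $f\mapsto f^{-1}$ has no fixed point, while every power of $\M$ has one. By \eqref{eq:translations}, the common period lies in $2\pi n\Z\times\V\Z$.
\end{proof}

\begin{corollary}
Every rectangular torus carries real analytic Bonnet pairs that do not cover a pair on a smaller torus.
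\end{corollary}

\section{Compact Bonnet pairs are not embedded}
\label{sec:embedded}

In this section $\Sigma$ is a closed connected oriented surface of any genus. We write $n$ for the Gauss map of an immersion and $H$ for its mean curvature, so that $df\wedge dn=-2Hn\,dA$. Quaternions carry the Euclidean inner product.

\subsection{The Dirac equation of an embedded surface}

Let $\qi_1,\qi_2,\qi_3$ be the imaginary units, and let $\D=\sum_j\qi_j\partial_j$ act on $\HH$-valued functions on $\R^3$. Suppose that $f$ embeds $\Sigma$ as the boundary of a domain $\Omega$, with $n$ pointing outward. Then
\begin{equation}\label{eq:green}
\int_\Omega\big(\ip{\D\phi,\D\sigma}-\ip{\nabla\phi,\nabla\sigma}\big)=\int_\Sigma\ip{df\wedge d\phi,\sigma}
\end{equation}
whenever $\nabla\phi$ has bounded support. Indeed, the integrand on the left is the divergence
\[
-\sum_k\partial_k\Big\langle\sum_{j\neq k}\qi_k\qi_j\partial_j\phi,\ \sigma\Big\rangle .
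\]
In a positive orthonormal frame $t_1,t_2,n$, its flux density is $\ip{t_1\partial_{t_2}\phi-t_2\partial_{t_1}\phi,\sigma}$.

\begin{proposition}\label{prop:kernel}
If $f:\Sigma\to\R^3$ is an embedding, then every smooth $g:\Sigma\to\HH$ with $df\wedge dg=0$ is constant.
\end{proposition}
\begin{proof}
Let $\Omega$ be the bounded side, and extend $g$ to a smooth function $\phi$ on $\overline\Omega$. By \eqref{eq:green},
\begin{equation}\label{eq:null}
\int_\Omega\ip{\D\phi,\D\sigma}=\int_\Omega\ip{\nabla\phi,\nabla\sigma}\qquad\text{for all }\sigma\in H^1(\Omega).
\end{equation}
Taking $\sigma=\phi$ shows that $\int_\Omega|\D\phi|^2=\int_\Omega|\nabla\phi|^2$. Call this number $c$.

The symbol of $\D$ at the frequency $\kappa$ is $|\kappa|$ times an isometry. So the Fourier transform gives $\sigma\in H^1_{\mathrm{loc}}(\R^3)$ with
\[
\D\sigma=1_\Omega\,\D\phi,\qquad \int_{\R^3}|\nabla\sigma|^2=c .
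\]
For this $\sigma$ both sides of \eqref{eq:null} equal $c$. Therefore
\[
\int_{\R^3}|\nabla\sigma-1_\Omega\nabla\phi|^2=c-2c+c=0 .
\]
Thus $\sigma$ is constant outside $\Omega$, and $\phi-\sigma$ is constant inside. The two traces of $\sigma$ on $\Sigma$ agree, so $g$ is constant.
\end{proof}

\begin{remark}
Taking $g=f^*$ shows that the Christoffel dual of an embedded isothermic torus never closes. Taking $g=Hf+n$ for constant $H$ recovers Alexandrov's theorem, of which a different spinorial proof is given in~\cite{HMZ}.
\end{remark}

\subsection{Rigidity}

Let $f^\pm$ be isometric immersions of $\Sigma$. Locally $df^-=\bar g\,df^+g$ and $n^-=\bar g\,n^+g$, for a unit quaternion $g$ that is unique up to sign. We recall the computation of~\cite{KPP}. Closedness of $df^-$ says that $\bar g\,df^+\wedge dg$ is real, so $df^+\wedge dg=\varrho\,g\,dA$ with $\varrho$ real. Then $df^-\wedge dn^-=-2(H^++\varrho)n^-dA$. Hence
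\begin{equation}\label{eq:dirac}
H^+=H^-\quad\Longleftrightarrow\quad df^+\wedge dg=0 .
\end{equation}
The sign of $g$ can be chosen globally if $f^+$ and $f^-$ are regularly homotopic. By \eqref{eq:g}, it can also be chosen globally for every pair that an isothermic torus yields.

\begin{theorem}\label{thm:noembedded}
Let $f^\pm:\Sigma\to\R^3$ be a smooth Bonnet pair.
\begin{enumerate}
\item If $g$ is globally defined, then neither $f^+$ nor $f^-$ is an embedding. This applies to regularly homotopic pairs, and to all pairs of Theorem~\ref{thm:bonnet} and of~\cite{Bonnet}.
\item In any case, $f^+$ and $f^-$ are not both embeddings.
\end{enumerate}
\end{theorem}
\begin{proof}
The first claim follows from \eqref{eq:dirac} and Proposition~\ref{prop:kernel}, since a constant $g$ makes $f^\pm$ congruent.

For the second claim we glue one side of $f^+$ to the opposite side of $f^-$. The result is flat away from $\Sigma$, has matching mean curvatures along $\Sigma$, and has zero mass. This is the rigidity case of the positive mass theorem with corners~\cite{ShiTam,Miao}. For completeness we give Witten's argument~\cite{Witten} in this setting.

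Reversing the orientation of $\Sigma$ if necessary, we assume that $n^-$ points into the unbounded side $\Omega^-$ of $f^-$. Let $\Omega^+$ be the side of $f^+$ out of which $n^+$ points. Glue their closures along $\Sigma$, using normal coordinates as a collar. The resulting $3$-manifold $W$ is orientable, hence spin. On $\Omega^\pm$ its spin structure differs from the Euclidean one by a real line bundle. So a spinor field on $W$ is a pair of $\HH$-valued functions $\sigma^\pm$ on $\overline{\Omega^\pm}$, twisted by these line bundles, with $\sigma^+=g\sigma^-$ on $\Sigma$.

The operator $\D$ is formally self-adjoint on $W$, since $n^+\sigma^+=g\,n^-\sigma^-$. By \eqref{eq:dirac}, we also have $df^+\wedge d\sigma^+=g\,df^-\wedge d\sigma^-$. So the two boundary terms from \eqref{eq:green} cancel, and
\begin{equation}\label{eq:witten}
\|\D\sigma\|_{L^2(W)}=\|\nabla\sigma\|_{L^2(W)}
\end{equation}
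for every piecewise smooth spinor field whose gradient has compact support.

We claim that the fields $\D\sigma$, with $\sigma$ compactly supported, are dense in $L^2$. Let $\omega\in L^2$ be orthogonal to all of them, so that $\D\omega=0$ weakly. In the collar, trivialize the spinors by $\sigma^-$ on one side and $\bar g\sigma^+$ on the other. Then $\D$ has Lipschitz leading coefficients and bounded lower order ones. Friedrichs' lemma~\cite{Friedrichs}, together with cutoff functions at infinity, gives smooth compactly supported $\omega_j\to\omega$ with $\D\omega_j\to0$ in $L^2$. By \eqref{eq:witten}, $\nabla\omega_j\to0$. So $|\omega|$ is constant, and it is zero because $W$ has infinite volume.

Now let $\phi$ be a constant unit spinor outside a large ball in $\Omega^-$, cut off to zero on the rest of $W$. Choose compactly supported $\sigma_j$ with $\D\sigma_j\to\D\phi$. By \eqref{eq:witten}, $\nabla(\phi-\sigma_j)\to0$ in $L^2$. By the Sobolev inequality, $\sigma_j\to0$ in $L^6$ near infinity in $\Omega^-$. By the Poincar\'e inequality, a subsequence of $\phi-\sigma_j$ then converges in $H^1_{\mathrm{loc}}$ to a spinor field $\sigma$ with $\nabla\sigma=0$ and $|\sigma|=1$. Hence $g=\sigma^+(\sigma^-)^{-1}$ is locally constant. So $f^+$ and $f^-$ differ by a rigid motion, a contradiction.
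\end{proof}

\end{document}
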